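\documentclass[reqno,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\B}{\mathcal B}
\newcommand{\Z}{\mathcal Z}
\newcommand{\A}{\mathcal A}
\newcommand{\ep}{\varepsilon}
\newcommand{\tn}{\tilde n}
\newcommand{\MF}{\mathrm{MF}}
\newcommand{\el}{\mathrm{el}}
\newcommand{\thm}{\mathrm{th}}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}{Proposition}[section]
\numberwithin{equation}{section}

\begin{document}
\title{Spectral gap and sharp plasma analogy for bosonic quantum Hall states}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Rougerie, Serfaty and Yngvason estimated the density of the bosonic Laughlin state, with a vortex of degree $m$ at the origin, by a mean-field analysis of the associated Coulomb gas. We determine the true size of the error, exactly for $m=0$ and $m\geq N^2$, and up to an arbitrarily small power in between. For the Laughlin state it is $N^{-1}$ on Lipschitz potentials and $N^{-1/2}$ in total variation. Away from the edge of the droplet the density is exponentially close to a constant and the pair correlation decays exponentially. The main ingredient is a proof of the conjectured uniform spectral gap of the bosonic contact interaction in the lowest Landau level. It is short and can be checked by hand.
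\end{abstract}

\tableofcontents

\section{Introduction}

Rapidly rotating Bose gases are expected to form the same kind of correlated liquids as electrons in the fractional quantum Hall effect. In the standard model the particles occupy the lowest Landau level and repel each other by a contact potential. The states of zero interaction energy are then the holomorphic multiples of Laughlin's function \cite{Lau}. To describe a quadratic plus quartic trap, Rougerie, Serfaty and Yngvason \cite{RSY} studied the normalized states
\begin{equation}\label{trial}
\Psi_m=c_m\prod_{j=1}^N z_j^m\prod_{i<j}(z_i-z_j)^2\,e^{-\sum_j|z_j|^2/2},\qquad m=0,1,2,\dots
\end{equation}
The function $|\Psi_m|^2$ is the Gibbs measure of a 2D Coulomb gas at inverse temperature $\beta=4$. Let $\mu_N^{(1)}$ be the first marginal of $N^N|\Psi_m(\sqrt N\,\cdot)|^2$. It is compared in \cite{RSY} with the probability density $\varrho^{\MF}$ minimizing
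\[
\int\Big(|z|^2-\frac{2m}N\log|z|\Big)\varrho-2\iint\varrho(z)\log|z-z'|\varrho(z')+\frac1N\int\varrho\log\varrho ,
\]
and with its electrostatic and thermal approximations, the probability densities
\[
\varrho^{\el}=\frac1{2\pi}\mathbf 1_{\{m/N\leq|z|^2\leq 2+m/N\}},\qquad \varrho^{\thm}\propto|z|^{2m}e^{-N|z|^2}.
\]
The main result \cite[Theorems 1.1 and 3.1]{RSY} bounds the error made in $\int V\mu_N^{(1)}$ by
\[
CN^{-1/2}\big(\log N\,\|\nabla V\|_{L^2}+\|\nabla V\|_{L^\infty}\big)\ \text{ if } m\lesssim N^2,\qquad CN^{1/2}m^{-1/4}\|V\|_{L^\infty}\ \text{ if } m\gg N^2 .
\]

Much has been learned since. For a fixed confining potential, the empirical measure is at Wasserstein distance of order $N^{-1/2}$ from equilibrium, up to logarithms \cite{RS,CHM}. As this is the interparticle distance, concentration of the empirical measure cannot give more. The rate $N^{-1}$ is known for test functions with several derivatives \cite{LS,BBNY,Ser}. The density is bounded \cite{Tho}, and the local limits in the bulk are translation invariant \cite{Leb}. To our knowledge, no power of $N$ beyond $N^{-1/2}$ was known at $\beta=4$ for Lipschitz test functions, and no power rate at all in total variation. The difficulty is to exclude density oscillations on the scale of the interparticle distance. These are seen numerically near the edge, with exponential damping \cite{CSA}.

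Our main result is expressed through
\[
w=\sqrt{m+2N}-\sqrt m\asymp\frac N{\sqrt{N+m}},\qquad \|V\|_N=\min\big\{\|V\|_{L^\infty},\,N^{-1/2}\|\nabla V\|_{L^\infty}\big\}.
\]
The number $w$ is the width of the droplet before rescaling.

\begin{teo}[\textbf{Plasma analogy with sharp rates}]\label{main}\mbox{}\\
For $N$ large enough the following holds, with constants independent of $N$, $m$ and $V$.
\begin{enumerate}
\item (Laughlin state). If $m=0$ and $\varrho=\varrho^{\MF}$ or $\varrho^{\el}$,
\[
\Big|\int V\big(\mu_N^{(1)}-\varrho\big)\Big|\leq CN^{-1/2}\|V\|_N .
\]
\item (Electrostatic regime). If $m\leq N^2$ and $\varrho=\varrho^{\MF}$ or $\varrho^{\el}$, then for every $\ep>0$
\[
\Big|\int V\big(\mu_N^{(1)}-\varrho\big)\Big|\leq C_\ep\,w^{-1+\ep}\|V\|_N .
\]
\item (Thermal regime). If $m\geq N^2$ and $\varrho=\varrho^{\MF}$ or $\varrho^{\thm}$,
\[
\Big|\int V\big(\mu_N^{(1)}-\varrho\big)\Big|\leq CNm^{-1/2}\|V\|_{L^\infty}.
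\]
\item (Optimality). For each $m\leq N^2$ there is a $V$ with $\|V\|_{L^\infty}\leq1$, $\|\nabla V\|_{L^\infty}\leq N^{1/2}$ and $|\int V(\mu_N^{(1)}-\varrho^{\el})|\geq c/w$. When $m=0$ this is also true for $\varrho^{\MF}$. For each $m\geq N^2$ we have $\|\mu_N^{(1)}-\varrho^{\thm}\|_{L^1}\geq cNm^{-1/2}$.
\end{enumerate}
\end{teo}

We expect Item 2 to hold with $\ep=0$ for every $m$, but we have proved this only for $m=0$.

The proof goes from the quantum problem to the plasma. We first show that the contact interaction has a spectral gap that is uniform in $N$, as conjectured in \cite[Section 2.1]{RSY}, and then deduce the density estimates. Section \ref{sec2} recalls the model and states the gap and screening theorems. Section \ref{sec3} proves the gap and a locality estimate. Section \ref{sec4} contains the analysis of the density.

\section{Bosons in the lowest Landau level}\label{sec2}

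\subsection{The model}

From now on lengths are not rescaled. The letters $C,c$ denote positive constants independent of $N$ and $m$.

\subsubsection*{The Bargmann space}
Let $\B$ be the space of entire functions that are square integrable for $\pi^{-1}e^{-|z|^2}dz$, with orthonormal basis $f_\ell=z^\ell/\sqrt{\ell!}$. Let $\B^N$ be its $N$-th symmetric power. We identify a wave function with its holomorphic factor. Orthogonal changes of the variables $z_1,\dots,z_N$ act unitarily on $\B^{\otimes N}$.

The magnetic translations $T_xf(z)=e^{\bar xz-|x|^2/2}f(z-x)$ satisfy
\begin{equation}\label{schur}
\frac1\pi\int_\C T_x|f_k\rangle\langle f_l|T_x^*\,dx=\delta_{kl}\,\mathrm{Id}.
\end{equation}
Let $e_x=T_xf_0$ and $\pi_x=|e_x\rangle\langle e_x|$, so that $|\langle e_x,e_y\rangle|=e^{-|x-y|^2/2}$. We write $a(f)$ for the annihilation operator of $f$, and $a_x=a(e_x)$, $n_x=a_x^*a_x$. The density of a state, normalized to mass $N$, is $\rho(x)=\pi^{-1}\langle n_x\rangle$. With $Y=\sum_jz_j$ we have
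\begin{equation}\label{transl}
\frac1\pi\int n_x\,dx=N,\qquad \frac1\pi\int x\,n_x\,dx=Y,\qquad [Y,n_x]=\bar\partial_xn_x,\qquad [Y^*,n_x]=-\partial_xn_x .
\end{equation}

\subsubsection*{The interaction and its zero modes}
Let $P_{ij}$ replace both $z_i$ and $z_j$ by $(z_i+z_j)/2$. This is the orthogonal projection on functions independent of $z_i-z_j$. By \eqref{schur}, $P_{ij}=\frac2\pi\int\pi_{x,i}\pi_{x,j}\,dx$. The interaction operator is
\[
H=\sum_{i<j}P_{ij}=\frac1\pi\int (a_x^*)^2a_x^2\,dx ,
\]
that is, $2\pi\mathcal I_N$ in the notation of \cite{RSY}. Its kernel $\Z$ consists of the multiples of $\Delta^2$ in $\B^N$, where $\Delta=\prod_{i<j}(z_i-z_j)$ \cite[Lemma 2.3]{RSY}. We call its elements zero modes and write $P$ for the projection on $\Z$. Annihilation operators map zero modes to zero modes. The operator $P$ commutes with translations, with $Y$ and $Y^*$, and with the angular momentum $L=\sum z_j\partial_{z_j}$.

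Since $n_x$ has integer spectrum and $\pi_{x,i}\pi_{x,j}\leq P_{ij}$,
\begin{equation}\label{occ}
n_x\leq1+\sum_{i<j}\pi_{x,i}\pi_{x,j}\leq1+H,\qquad a^*(T_xf_1)\,a(T_xf_1)\leq C(1+H).
\end{equation}
The second bound follows from the first because $|f_1\rangle\langle f_1|\leq C\int_{|v|<1}\pi_v\,dv$, both sides being diagonal in the basis $(f_\ell)$. As $\bar\partial_x\pi_x=|T_xf_1\rangle\langle e_x|$, every normalized zero mode has
\begin{equation}\label{apriori}
\rho\leq1/\pi,\qquad |\nabla\rho|\leq C .
\end{equation}

\subsubsection*{The droplet}
Set $R_-=\sqrt m$, $R_+=\sqrt{m+2N}$, $\A=\{R_-\leq|x|\leq R_+\}$ and
\[
\rho_0=\frac1{2\pi},\qquad \bar\rho=\rho_0\mathbf 1_\A,\qquad \delta(x)=\mathrm{dist}(x,\partial\A).
\]
Then $\bar\rho(x)=\varrho^{\el}(x/\sqrt N)$, the density of $\Psi_m$ is $\mu_N^{(1)}(x/\sqrt N)$, and $N\asymp wR_+$.

\subsection{Main results}

\begin{teo}[\textbf{Uniform spectral gap}]\label{gap}\mbox{}\\
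For every $N$ we have $H^2\geq\frac1{75}H$ on $\B^N$.
\end{teo}

In particular the gaps entering the criteria for strong correlations of \cite[Theorem 2.2]{RSY} are all at least $1/(150\pi)$.

\begin{teo}[\textbf{Screening in the Laughlin state}]\label{screen}\mbox{}\\
Let $\rho$ and $\rho^{(2)}$ be the one- and two-point correlation functions of $\Psi_0$, so that $\delta(x)=\big||x|-\sqrt{2N}\big|$. For $N$ large enough and all $x,y$,
\begin{align}
|\rho(x)-\bar\rho(x)|&\leq Ce^{-c\delta(x)},\label{flat}\\
|\rho^{(2)}(x,y)-\rho(x)\rho(y)|&\leq Ce^{-c|x-y|}+Ce^{-c(\delta(x)+\delta(y))}.\label{cluster}
\end{align}
\end{teo}

\subsection{Discussion}

For fermions at filling $1/3$ the gap was recently established in \cite{OAI,SK}, and the constant was improved in \cite{Gao}. These works verify Knabe's criterion $H^2\geq\gamma H$ \cite{Kna} by comparing the normal ordered square of $H$ with symmetry averaged sums of squares, using computer-generated certificates. We owe this general scheme to them. We know of no earlier proof for bosons. Ours needs only two explicit families of inequalities and a table with ten columns.

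Exponential clustering for Laughlin states has been proved on thin cylinders, see \cite{JLS,SW}. The fluid phase obtained in \cite{BL} concerns, as far as we know, the plasma at high temperature and not at $\beta=4$.

That a gap implies locality is a familiar principle \cite{HK}. We implement it by a representation of Helffer--Sj\"ostrand type \cite{HS} and the Combes--Thomas argument \cite{CT}. This avoids Lieb--Robinson bounds, which are delicate for bosons. Because the ground state is highly degenerate, further arguments are needed to reach the density. For $m=0$ we use that no zero mode has less angular momentum than $\Psi_0$. This fails for $m>0$, and the argument replacing it causes the loss of $w^\ep$.

\section{The spectral gap of the interaction operator}\label{sec3}

\subsection{A representation on pair amplitudes}

Let $N\geq2$. Let $\mathcal K\subset\B^{\otimes N}$ consist of the functions that are independent of $z_1-z_2$ and symmetric in $z_3,\dots,z_N$. For $j\geq3$ we use the orthonormal coordinates
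\[
u=\frac{z_1-z_2}{\sqrt2},\qquad \xi_j=\frac{z_1+z_2-2z_j}{\sqrt6},\qquad c_j=\frac{z_1+z_2+z_j}{\sqrt3}.
\]
The transposition $S_{1j}$ fixes $c_j$ and acts by
\begin{equation}\label{swap}
u\mapsto\tfrac12u-\tfrac{\sqrt3}2\xi_j,\qquad \xi_j\mapsto-\tfrac{\sqrt3}2u-\tfrac12\xi_j .
\end{equation}
Let $\Pi_j^\ell$ project on degree $\ell$ in $\xi_j$. On $\mathcal K$ define
\[
\mathsf N_\ell=\sum_{j\geq3}\Pi^\ell_j,\qquad H'=\sum_{3\leq i<j}P_{ij},\qquad \Box=1+H'+\sum_{\ell\geq0}\omega_\ell\,\mathsf N_\ell ,
\]
where $\omega_\ell=2(-1/2)^\ell$ for $\ell\neq1$ and $\omega_1=1$. Finally let $D=\binom N2^{1/2}P_{12}:\B^N\to\mathcal K$.

\begin{lem}[\textbf{Intertwining}]\label{inter}\mbox{}\\
We have $D^*D=H$ and $DH=\Box D$.
\end{lem}

\begin{proof}
The first identity follows from symmetry. Let $F\in\B^N$ and $\phi=P_{12}F$. Then $P_{2j}F=S_{1j}\phi$ and $P_{1j}F=S_{2j}\phi$. By \eqref{swap}, both $P_{12}S_{1j}$ and $P_{12}S_{2j}$ act on $\phi$ as $\sum_\ell(-1/2)^\ell\Pi_j^\ell$. Hence
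\[
P_{12}HF=\phi+H'\phi+2\sum_\ell(-1/2)^\ell\,\mathsf N_\ell\phi .
\]
The part of $F$ that is linear in $(u,\xi_j)$ is symmetric in $z_1,z_2,z_j$, so it vanishes. Thus $\mathsf N_1\phi=0$, and the value of $\omega_1$ is immaterial.
\end{proof}

\subsection{Two families of inequalities}

Define $\kappa_{J\ell}$ by
\begin{equation}\label{kappa}
\sum_{\ell\geq0}\kappa_{J\ell}\,q^\ell=\frac1{1+q/2}\Big(\frac{q+1/2}{1+q/2}\Big)^J .
\end{equation}

\begin{lem}[\textbf{Exchange and exclusion}]\label{families}\mbox{}\\
For all integers $J,p\geq0$ we have $|\kappa_{J\ell}|\leq1$ and, on $\mathcal K$,
\begin{align}
\sum_\ell\kappa_{J\ell}\,\mathsf N_\ell&\geq-1,\label{exch}\\
\frac23\sum_\ell\binom p\ell\frac{2^{p-\ell}}{3^p}\,\mathsf N_\ell&\leq1+H'.\label{excl}
\end{align}
\end{lem}

\begin{proof}
By \eqref{swap}, the coefficient of $u^J\xi_j^\ell$ in $S_{1j}(u^J\xi_j^\ell)$ is
\[
\sum_i\binom Ji\binom\ell i\Big(\frac34\Big)^i\Big(\frac12\Big)^{J-i}\Big(-\frac12\Big)^{\ell-i}.
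\]
Summing against $q^\ell$ shows that this is $\kappa_{J\ell}$. It is a diagonal entry of a unitary operator, so $|\kappa_{J\ell}|\leq1$. For $\phi\in\mathcal K$ let $\Phi=u^J\phi/\sqrt{J!}$. Since $S_{1j}$ preserves the total degree in $(u,\xi_j)$,
\[
\Big\langle\Phi,\Big(1+\sum_{j\geq3}S_{1j}\Big)\Phi\Big\rangle=\|\phi\|^2+\sum_\ell\kappa_{J\ell}\langle\phi,\mathsf N_\ell\phi\rangle .
\]
The function $\Phi$ is symmetric in $z_3,\dots,z_N$. On such functions $(1+\sum_jS_{1j})/(N-1)$ acts as the symmetrization in $z_1,z_3,\dots,z_N$, which is an orthogonal projection. This proves \eqref{exch}.

Next let $\zeta=(z_1+z_2)/\sqrt2$. Let $\Lambda_x$ project the pair $(1,2)$ on the translate by $x$ of $\zeta^p/\sqrt{p!}$. Applying \eqref{occ} to the other particles gives
\[
\Lambda_x\sum_{j\geq3}\pi_{x,j}\leq\Lambda_x+\sum_{3\leq i<j}\pi_{x,i}\pi_{x,j}.
\]
Integrate against $2\,dx/\pi$. The right side becomes $1+H'$. On the left, $\zeta=\sqrt{2/3}\,c_j+\sqrt{1/3}\,\xi_j$, so
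\[
\frac{\zeta^p}{\sqrt{p!}}=\sum_\ell\Big(\binom p\ell\frac{2^{p-\ell}}{3^p}\Big)^{1/2}f_{p-\ell}(c_j)f_\ell(\xi_j).
\]
Translating the three particles by $x$ translates $c_j$ by $\sqrt3x$ and does not affect $\xi_j$. Formula \eqref{schur} in the variable $c_j$ now gives the left side of \eqref{excl}.
\end{proof}

\subsection{Proof of the gap}

\begin{pro}[\textbf{Coercivity}]\label{coer}\mbox{}\\
On all of $\mathcal K$ we have $\Box\geq\frac1{75}(1+H')$.
\end{pro}

Theorem \ref{gap} follows at once, since $H^2=D^*\Box D$ by Lemma \ref{inter}.

\begin{proof}
\emph{Step 1. (The weights).} Define $\alpha_J\geq0$ and $\beta_p\geq0$ by
\[
\sum_J\alpha_Jt^J=0.508\Big(\frac{15}{17}\Big)^3\frac{t^2}{(1-4t/17)^3},\qquad \beta_{10}=0.19,\qquad \beta_p=3\Big(\frac34\Big)^p\ \ (p\geq23),
\]
all other $\beta_p$ being zero. The decimals here are exact. We have
\begin{equation}\label{cost}
\sum_J\alpha_J=0.508\Big(\frac{15}{13}\Big)^3<0.7804,\qquad \sum_p\beta_p=0.19+12\Big(\frac34\Big)^{23}<0.2061 .
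\end{equation}
Put $A_\ell=\sum_J\alpha_J\kappa_{J\ell}$ and $B_\ell=\frac23\sum_p\beta_p\binom p\ell2^{p-\ell}3^{-p}$. By \eqref{kappa},
\[
\sum_\ell A_\ell q^\ell=0.127\,\frac{(1+2q)^2}{(1+0.3q)^3}.
\]
Therefore
\[
2^\ell A_\ell=0.127\,(-0.6)^\ell\,\frac{289\ell^2-493\ell+18}{18},\qquad
2^\ell B_\ell=0.19\Big(\frac23\Big)^{11}\binom{10}\ell+\frac4{2^{23}}\sum_{i\leq\ell}\binom{23}i .
\]

\emph{Step 2. (Verification).} We claim that $A_\ell-B_\ell\leq\omega_\ell$ for every $\ell$. For $\ell\leq9$ this is read from the following table.
{\footnotesize
\[
\setlength{\arraycolsep}{3pt}
\begin{array}{c|cccccccccc}
\ell&0&1&2&3&4&5&6&7&8&9\\\hline
2^\ell A_\ell\leq&0.127&0.788&0.478&-1.7373&2.4415&-2.621&2.4571&-2.118&1.727&-1.350\\
2^\ell B_\ell\geq&0&0&0&0.2635&0.4612&0&0.4612&0&0&0.809\\
2^\ell\omega_\ell&2&2&2&-2&2&-2&2&-2&2&-2
\end{array}
\]}
The sequence $2^\ell|A_\ell|$ decreases for $\ell\geq8$, which settles even $\ell\geq10$. For odd $\ell\geq11$ we have $A_\ell<0$, and $2^\ell B_\ell\geq2$ because $\sum_{i\leq11}\binom{23}i=2^{22}$.

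\emph{Step 3. (Conclusion).} Since $\mathsf N_\ell\geq0$, Lemma \ref{families} and \eqref{cost} give
\[
\Box\geq1+H'+\sum_\ell(A_\ell-B_\ell)\mathsf N_\ell\geq1+H'-0.7804-0.2061(1+H')\geq\frac{1+H'}{75}.\qedhere
\]
\end{proof}

\subsection{Locality of the projection on zero modes}

Let $\tn_x=Pn_xP$, regarded as an operator on $\Z$. By \eqref{occ}, $0\leq\tn_x\leq1$.

\begin{pro}[\textbf{Exponential locality}]\label{local}\mbox{}\\
For normalized zero modes $\psi,\psi'$ of $N-1$ particles,
\begin{equation}\label{loc1}
|\langle a_x^*\psi',(1-P)\,a_y^*\psi\rangle|\leq Ce^{-c|x-y|}.
\end{equation}
Consequently
\begin{equation}\label{loc2}
\|Pn_x(1-P)n_yP\|+\|[\tn_x,\tn_y]\|\leq Ce^{-c|x-y|}.
\end{equation}
\end{pro}

\begin{proof}
\emph{Step 1. (Passing to position space).} Lemma \ref{inter} and Proposition \ref{coer} give $1-P=D^*\Box^{-1}D$. Define an isometry $I:\mathcal K\to L^2(\C;\B^{N-2})$ by the partial scalar product $(I\phi)(v)=\sqrt{2/\pi}\,\langle e_v\otimes e_v|\phi$. Then $(IDF)(v)=\pi^{-1/2}a_v^2F$. Since $a_v^2a_y^*\psi=2\langle e_v,e_y\rangle a_v\psi$,
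\begin{equation}\label{source}
\|(IDa_y^*\psi)(v)\|\leq Ce^{-|v-y|^2/2}.
\end{equation}
Let $\widehat\Box=1+H'+I(\sum_\ell\omega_\ell\mathsf N_\ell)I^*$. This operator acts as $\Box$ on the range of $I$ and as $1+H'$ on the orthogonal complement. So $\widehat\Box\geq(1+H')/75$ and $\widehat\Box^{-1}I=I\Box^{-1}$.

\emph{Step 2. (Decay of the kernel).} The operator-valued kernel $k(v,v')$ of the last term of $\widehat\Box$ satisfies
\begin{equation}\label{kernel}
\|(1+H')^{-1/2}k(v,v')(1+H')^{-1/2}\|\leq Ce^{-c|v-v'|^2}.
\end{equation}
Indeed $\sum_\ell\omega_\ell\mathsf N_\ell=2\sum_jP_{12}S_{1j}+2\mathsf N_1$ on $\mathcal K$. The first sum has kernel $\frac4\pi\langle e_v,e_{v'}\rangle a_{v'}^*a_v$, and \eqref{occ} applies. For the second, \eqref{schur} gives $\Pi^1_j=\frac3\pi\int|\chi_s\rangle\langle\chi_s|\,ds$, where $\chi_s$ is the translate by $s$ of the three-particle function $\xi_j$. The partial scalar product $\langle e_v\otimes e_v|\chi_s$ is a combination of $T_sf_0$ and $T_sf_1$ with coefficients at most $C(1+|v-s|)e^{-|v-s|^2}$. Applying \eqref{occ} again and integrating over $s$ proves \eqref{kernel}.

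\emph{Step 3. (Exponential weights).} Let $\vartheta(v)=c_0\min(|v-y|,|x-y|)$ with $c_0\leq1$. The kernel of $e^{\vartheta}\widehat\Box e^{-\vartheta}-\widehat\Box$ is $(e^{\vartheta(v)-\vartheta(v')}-1)k(v,v')$. By \eqref{kernel} and Schur's test, its quadratic form is bounded in modulus by $Cc_0(1+H')$. For a small absolute constant $c_0$ we get $\mathrm{Re}\,(e^{\vartheta}\widehat\Box e^{-\vartheta})\geq1/150$, hence $\|e^{\vartheta}\widehat\Box^{-1}e^{-\vartheta}\|\leq150$. Together with \eqref{source} this proves \eqref{loc1}.

For \eqref{loc2}, note that $a_yP$ is a contraction with values in the zero modes, and that $[n_x,n_y]=\langle e_x,e_y\rangle a_x^*a_y-\langle e_y,e_x\rangle a_y^*a_x$.
\end{proof}

\section{The density of quantum Hall states}\label{sec4}

\subsection{A priori bounds and the mean-field profile}

The density of $\Psi_m$ has the form
\begin{equation}\label{mixture}
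\rho(x)=\frac1\pi\sum_{\ell=m}^{m+2N-2}p_\ell\,\frac{|x|^{2\ell}}{\ell!}e^{-|x|^2},\qquad p_\ell\geq0,\quad \sum p_\ell=N,\quad \sum\ell p_\ell=N(m+N-1).
\end{equation}
Two consequences are
\begin{equation}\label{moments}
\int(\rho-\bar\rho)=\int|x|^2(\rho-\bar\rho)=0,\qquad \rho\leq\pi^{-1}e^{-\delta^2}\ \text{ outside }\A .
\end{equation}
For the last bound, compare each term with its value on the nearest boundary circle using $\log t\leq t-1$, and then use \eqref{apriori}.

The next lemma is a finite-$N$ form of the incompressibility studied in \cite{LRY}. It rests on the well-known dominance property of Laughlin polynomials, see for instance \cite{BH}. Let $k_d(x)=(1-|x|^2/d^2)_+$, so that $\int k_d=\pi d^2/2$.

\begin{lem}[\textbf{Incompressibility}]\label{incomp}\mbox{}\\
For every normalized zero mode and every $d>0$,
\begin{equation}\label{ud}
u_d:=\tfrac12+k_d*(\rho_0-\rho)\geq0 .
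\end{equation}
For the state $\Psi_m$ we have in addition $\int|x|(\bar\rho-\rho)\leq w$.
\end{lem}

\begin{proof}
Suppose $F$ is divisible by $\Delta^2\prod z_j^m$. In any $k$ of the variables, each monomial of $F$ has total degree at least $\sum_{i<k}(m+2i)$. By the majorization inequality, its exponents satisfy
\begin{equation}\label{major}
\sum_jg_{\ell_j}\leq\sum_{i=0}^{N-1}g_{m+2i}
\end{equation}
for every convex nonincreasing sequence $(g_\ell)$. For $\Psi_m$ the total degree is exactly $\sum_{i<N}(m+2i)$, so \eqref{major} holds for every convex sequence.

The potential $g(|x|^2)$ acts diagonally on $(f_\ell)$, with eigenvalues $g_\ell=\int_0^\infty g(s)s^\ell e^{-s}ds/\ell!$. These inherit convexity and monotonicity from $g$. For $g(|x|^2)=k_d(x)$ and $m=0$ we obtain
\[
\int k_d\,\rho\leq\sum_{i\geq0}g_{2i}\leq\frac12\sum_\ell g_\ell+\frac12g_0\leq\rho_0\int k_d+\frac12 .
\]
Translation invariance of $\Z$ gives \eqref{ud}. For $g(s)=-\sqrt s$, Jensen's inequality gives $-g_\ell\geq\sqrt\ell$. Hence $\int|x|\rho\geq\sum_i\sqrt{m+2i}$ for $\Psi_m$. Since $\int|x|\bar\rho\leq\sum_i\sqrt{m+2i+2}$, the difference is at most $w$.
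\end{proof}

Let $\rho^{\MF}(x)=\varrho^{\MF}(x/\sqrt N)$. By \cite[Proposition 3.1]{RSY} and its proof, $\rho^{\MF}=\rho_0e^{-v}$ with $v\geq0$ radial. The Euler--Lagrange equation and Newton's theorem give
\begin{equation}\label{EL}
rv'(r)=2r^2-2m-4Q(r),\qquad Q(r)=\int_{|x|<r}\rho^{\MF}.
\end{equation}

\begin{lem}[\textbf{The mean-field profile}]\label{mf}\mbox{}\\
We have $|\rho^{\MF}-\bar\rho|\leq Ce^{-c\delta}$ and $\int|x|^2(\rho^{\MF}-\bar\rho)=N$.
\end{lem}

\begin{proof}
Multiplying \eqref{EL} by $\rho^{\MF}$ and integrating gives $2N=2\int|x|^2\rho^{\MF}-2mN-2N^2$, which is the second claim. Since $0\leq Q\leq N$, \eqref{EL} also gives $v\geq\delta^2$ outside $\A$. The masses inside the hole and beyond $R_+$ are thus at most $CR_-$ and $CR_+$.

Away from the origin the Laplacian of $v$ is $4(1-e^{-v})\geq0$. So $v$ decreases up to some $r_*\in[R_-,R_+]$ and then increases, and $Q(r_*)=\int_{|x|<r_*}\bar\rho$. The integrals of $\rho_0-\rho^{\MF}$ over the parts of $\A$ inside and outside $r_*$ are therefore at most $CR_-$ and $CR_+$. By monotonicity, $v\leq1$ on $\A\cap\{\delta\geq C\}$. There the Laplacian of $v$ is at least $2v$. Comparison with $I_0(\sqrt2|\cdot-x|)$ on the ball $B(x,\delta(x)-C)$ gives $v(x)\leq Ce^{-c\delta(x)}$.
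\end{proof}

We now reformulate Items 1 and 2 of Theorem \ref{main}. Let $m\leq N^2$, so that $w\geq1/2$. By scaling and $N\asymp wR_+$, it suffices to bound $\int V(\rho-\bar\rho)$ and $\int V(\rho^{\MF}-\bar\rho)$ by $CR_+$, respectively $C_\ep R_+w^\ep$, for all $V$ with
\[
|V(x)-V(y)|\leq1+|x-y| .
\]
We may assume that $V$ is radial. Write $V=b_0+b_1|x|^2+V_0$, where $V_0$ vanishes on $\partial\A$ and $|b_1|\leq C/R_+$. For $m=0$ take $b_1=0$. Then $|V_0|\leq C(1+\delta)^2$ everywhere, and
\begin{equation}\label{V0}
|V_0(x)|\leq C(1+\delta(x)),\qquad |V_0(x)-V_0(y)|\leq C(1+|x-y|)\qquad (x,y\in\A).
\end{equation}
Lemma \ref{mf} gives $|\int V(\rho^{\MF}-\bar\rho)|\leq CR_++|b_1|N\leq CR_+$. By \eqref{moments}, it remains to estimate
\begin{equation}\label{goal}
\int_\A V_0\,(\rho-\rho_0).
\end{equation}
In particular Item 1 follows from \eqref{flat}.

\subsection{The Laughlin state}

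\begin{proof}[Proof of Theorem \ref{screen}]
Write $\Psi=\Psi_0$, $R=\sqrt{2N}$ and $\nu(|x|)=\langle\tn_x\rangle=\pi\rho(x)$. Let $O_x$ be either $\tn_x$ or $\tn_x^2$, and $o(|x|)=\langle O_x\rangle$.

\emph{Step 1. (A rank one identity).} Let $E_k$ project on the zero modes with $L=N(N-1)+k$. Then $E_k=0$ for $k<0$, $E_0=|\Psi\rangle\langle\Psi|$ and $E_1=N^{-1}|Y\Psi\rangle\langle Y\Psi|$. Also $Y^*\Psi=0$, so \eqref{transl} gives $\langle Y\Psi,O_r\Psi\rangle=-o'(r)/2$ for $r>0$. Since $\tn_{se^{i\theta}}=e^{-i\theta L}\tn_se^{i\theta L}$,
\[
\langle O_r\,\tn_{se^{i\theta}}\rangle=\sum_{k\geq0}e^{-ik\theta}\langle O_r\Psi,E_k\tn_s\Psi\rangle .
\]
The term $k=0$ is real. Subtracting the complex conjugate and taking Fourier coefficients, we find
\[
\frac{o'(r)\nu'(s)}{4N}=\frac1{2\pi}\int_{-\pi}^\pi(e^{i\theta}-1)\big\langle[O_r,\tn_{se^{i\theta}}]\big\rangle\,d\theta .
\]
Now use \eqref{loc2} and $|r-se^{i\theta}|^2=(r-s)^2+rs|e^{i\theta}-1|^2$. This gives
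\begin{equation}\label{rankone}
|o'(r)\,\nu'(s)|\leq\frac{CN}{1+rs}\,e^{-c|r-s|}.
\end{equation}
Thus the density can vary appreciably near one radius only.

\emph{Step 2. (This radius is the edge).} By \eqref{moments},
\begin{equation}\label{mom2}
-\int_0^\infty s^2\nu'\,ds=N,\qquad -\int_0^\infty s^4\nu'\,ds=NR^2 .
\end{equation}
The function $g(s)=s|\nu'(s)|/R$ satisfies $g(r)g(s)\leq Ce^{-c|r-s|}$. Let $g_*=g(s_*)$ be its maximum on $[0,2R]$. The exterior bound in \eqref{moments} shows that $s>2R$ contributes $o(1)$ to the first integral in \eqref{mom2}. Hence
\[
\frac18\leq\int_0^{2R}g\leq\int_\R\min\big(g_*,Cg_*^{-1}e^{-c|r-s_*|}\big)\,dr\leq Cg_*\log(2+1/g_*).
\]
It follows that $g_*\geq c$ and $g(r)\leq Ce^{-c|r-s_*|}$ for all $r$. Then \eqref{mom2} gives
\[
N|s_*^2-R^2|\leq R\int_0^\infty s\,|s^2-s_*^2|\,g(s)\,ds\leq CR^3 .
\]
So $|s_*-R|\leq C$ and $|\nu'(s_*)|\geq c$. Take $s=s_*$ in \eqref{rankone}. For $r\leq R/2$ the prefactor can be absorbed in the exponential. We obtain $|o'(r)|\leq Ce^{-c|r-R|}$, and therefore
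\begin{equation}\label{const}
|o(r)-o(0)|\leq Ce^{-c(R-r)}\qquad(r\leq R).
\end{equation}

\emph{Step 3. (The value of the constant).} Let $\lambda_N=\nu(0)$. By \eqref{const} and the normalization, $\lambda_N\to1/2$. We now compare $\lambda_N$ with $\lambda_{N-1}$. Let $M=2N-2$ and $b=a(f_M)$. The coefficient of $z_N^M$ in $\Delta^2$ is the Laughlin polynomial in $N-1$ variables. So $b\Psi$ is the Laughlin state of $N-1$ particles times $\sqrt{p_M}$, with
\[
p_M=\pi N\,M!\,\frac{Z_{N-1}}{Z_N},\qquad Z_N=\int|\Delta|^4e^{-\sum|z_j|^2}.
\]
The operator $b$ commutes with $n_0$, and $Pb^*b\Psi=p_M\Psi$ by conservation of $L$. Thus
\[
p_M(\lambda_{N-1}-\lambda_N)=\langle n_0\Psi,(1-P)b^*b\Psi\rangle .
\]
Moreover $b^*$ is the average of $e^{iM\theta}a^*_{Re^{i\theta}}$ over $\theta$, divided by $R^Me^{-R^2/2}/\sqrt{M!}\geq cR^{-1/2}$. By \eqref{loc1},
\begin{equation}\label{step}
|\lambda_{N-1}-\lambda_N|\leq C(R/p_M)^{1/2}e^{-cR}.
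\end{equation}

To bound $p_M$ from below, let $\gamma(z)=(\pi N)^{-1}e^{-|z|^2/N}$. With expectations taken in $|\Psi|^2$ we have $\mathbb E|z_N|^2=N$. By Jensen's inequality and symmetry,
\[
\log\frac{Z_{N-1}}{Z_N}=\log\mathbb E\Big[\frac{\gamma(z_N)e^{|z_N|^2}}{\prod_{j<N}|z_N-z_j|^4}\Big]\geq N-\frac4N\,\mathbb E\log|\Delta|^2-C\log N .
\]
Hadamard's inequality for the matrix $(z_i^j/\sqrt{2^jj!})$ gives $|\Delta|^2\leq e^{\sum|z_i|^2/2}\prod_{j<N}2^jj!$. With Stirling's formula,
\[
\frac4N\,\mathbb E\log|\Delta|^2\leq2N\log(2N)-N+C\log N .
\]
Hence $\log(Z_{N-1}/Z_N)\geq-\log M!-C\log N$, that is, $p_M\geq N^{-C}$. Summing \eqref{step} over all larger particle numbers gives $|\lambda_N-1/2|\leq Ce^{-cR}$. Together with \eqref{const} and \eqref{moments}, this proves \eqref{flat}.

\emph{Step 4. (Clustering).} By normal ordering and \eqref{loc2},
\[
\pi^2\rho^{(2)}(x,y)=\langle\tn_x\tn_y\rangle+O(e^{-c|x-y|}).
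\]
The variance of $\tn_x$ vanishes at $x=0$, because $\tn_0$ commutes with $L$. By \eqref{const} for both choices of $O$, it is at most $Ce^{-c\delta(x)}$ in $\A$. Outside $\A$ it is at most $\langle\tn_x\rangle\leq e^{-\delta(x)^2}$. The Cauchy--Schwarz inequality gives \eqref{cluster}.
\end{proof}

\subsection{The electrostatic regime}

Here the idea is to stir the liquid by a flow that preserves $\Z$. If the density had fine structure, the flow would transport charge over long distances, and Lemma \ref{incomp} forbids this. The following estimate holds for every zero mode.

\begin{pro}[\textbf{Rigidity of zero modes}]\label{rigid}\mbox{}\\
Let $\rho$ be the density of a normalized zero mode and $d\geq2$. Let $G$ be a real function supported in $B(x_0,d)$. Assume either that $|G|\leq C_0$, or that $|\nabla^kG|\leq C_k\lambda^{2-k}$ for all $k\geq0$ and some $1\leq\lambda\leq d$. Then for every $\ep>0$
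\[
\Big|\int G\,\nabla\rho\Big|\leq C_\ep\,d^{1+\ep}h,\qquad h=1+d^{-2}\int_{B(x_0,3d)}u_d ,
\]
where $C_\ep$ depends only on $\ep$ and the $C_k$.
\end{pro}

\begin{proof}
Take $x_0=0$ and call the state $\Psi$. Let $X=\frac1\pi\int G(y)\tn_y\,dy$. Let $\rho_s$ be the density of the zero mode $e^{-isX}\Psi$, and
\[
\Phi(s)=\int x\,(\rho_s-\rho)\,dx,\qquad |s|\leq1 .
\]

\emph{Step 1. (Little charge is transported).} By \eqref{loc2}, $|\rho_s-\rho|\leq Cd^2e^{-c(|x|-d)_+}$. The function $\sigma=k_d*(\rho_s-\rho)$ therefore satisfies $\int_{|x|>3d}(1+|x|)|\sigma|\leq C$. It has integral zero. Applying \eqref{ud} to $\rho_s$ gives $\sigma\leq u_d$. Hence
\[
\int_{|x|<3d}|\sigma|\leq2\int_{|x|<3d}u_d+C .
\]
Since $\int x\sigma=\frac\pi2d^2\Phi(s)$, we conclude that $|\Phi(s)|\leq Cdh$.

\emph{Step 2. (Nested commutators).} Let $K_k(y_0,\dots,y_k)=[\tn_{y_k},[\dots,[\tn_{y_1},\tn_{y_0}]]]$ and $K_0(y_0)=\tn_{y_0}$. For $k\geq1$,
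\begin{equation}\label{nested}
\|K_k\|\leq C_k'\,e^{-c\,\mathrm{diam}\{y_0,\dots,y_k\}/k}.
\end{equation}
To see this, split the points into two groups at mutual distance at least $\mathrm{diam}/k$. Consider the first $y_i$ that is not in the group of $y_0$, and apply \eqref{loc2} and the Leibniz rule to the $i$-th commutator.

From \eqref{transl} we get
\begin{equation}\label{sumrules}
\int[\tn_y,K_k]\,dy=0,\qquad \frac1\pi\int y\,[\tn_y,K_k]\,dy=\bar\partial K_k,\qquad \frac1\pi\int\bar y\,[\tn_y,K_k]\,dy=-\partial K_k ,
\end{equation}
where the derivatives move all points $y_i$ together. These identities hold between polynomial zero modes, and they extend to $\Z$ because the integrals converge in norm by \eqref{nested}. In particular
\[
\Phi'(s)=-i\int G\,\bar\partial\rho_s .
\]

\emph{Step 3. (Higher derivatives).} We claim that $|\Phi^{(k)}(s)|\leq C_k''d^3$ for all $k\geq1$. If $|G|\leq C_0$, this follows from \eqref{nested} and
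\[
\Phi^{(k)}(s)=\frac{i^k}\pi\int x\,\big\langle e^{isX}(\mathrm{ad}_X^k\,\tn_x)e^{-isX}\big\rangle\,dx .
\]
In the second case, call admissible a finite sum of operators
\[
\int\varphi(x,\mathbf t)\,K_j(x,x+t_1,\dots,x+t_j)\,dx\,d\mathbf t ,
\]
where $\varphi$ vanishes for $|x|>d$ and $|\partial_x^\alpha\varphi|\leq C_\alpha\lambda^{1-|\alpha|}(1+|\mathbf t|)^n$ for some $n$ and all $\alpha$. By \eqref{nested} such an operator has norm at most $C\lambda d^2\leq Cd^3$. The derivative $\Phi'(s)$ is the expectation of $\frac i\pi\int\bar\partial G\,\tn_x\,dx$, which is admissible. So it suffices to show that $\mathrm{ad}_X$ preserves admissibility.

In $[X,K_j]=\frac1\pi\int G(x+t)[\tn_{x+t},K_j]\,dt$, expand
\[
G(x+t)=G(x)+t\,\partial G(x)+\bar t\,\bar\partial G(x)+\mathsf R(x,t),\qquad |\partial_x^\alpha\mathsf R|\leq C\lambda^{-|\alpha|}|t|^2 .
\]
The remainder gives an admissible term of order $j+1$. By \eqref{sumrules} the constant gives zero and the linear terms give $\partial G\,\bar\partial K_j-\bar\partial G\,\partial K_j$. After integrating by parts in $x$, the latter is a term of order $j$ with coefficient $\bar\partial G\,\partial\varphi-\partial G\,\bar\partial\varphi$. This is admissible, because the factor $\lambda$ from $\nabla G$ is offset by the derivative on $\varphi$.

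\emph{Step 4. (Interpolation).} For $0<\tau\leq1$, Taylor's formula and the equivalence of norms on polynomials of degree less than $k$ give
\[
|\Phi'(0)|\leq C\big(\tau^{-1}\sup|\Phi|+\tau^{k-1}\sup|\Phi^{(k)}|\big),
\]
with $C$ depending on $k$. Take $\tau=d^{-\ep}$ and $(k-1)\ep\geq2$.
\end{proof}

We return to $\Psi_m$ with $1\leq m\leq N^2$ and fix a small $\ep>0$. Until the end of this subsection constants may depend on $\ep$. Let
\[
\Theta(x)=\frac{(|x|-R_-)(R_+-|x|)}w .
\]
In $\A$ we have $\delta/2\leq\Theta\leq\delta$ and $|\nabla^k\Theta|\leq C_k\delta^{1-k}$. Outside $\A$ we have $\Theta\leq0$. Let $\Lambda$ range over the powers of $2$ between a large constant $\Lambda_0$ and $w$, and set
\[
d=\Lambda^{1-\ep},\qquad \A_\Lambda=\{\Lambda/2\leq\Theta\leq2\Lambda\},\qquad |\A_\Lambda|\leq CR_+\Lambda .
\]

\begin{lem}[\textbf{Counting holes}]\label{holes}\mbox{}\\
For each $\Lambda$ we have $\displaystyle\frac\Lambda{d^2}\int_{\A_\Lambda}(1+u_d)\leq CR_+w^{2\ep}$.
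\end{lem}

\begin{proof}
By \eqref{moments} and Lemma \ref{incomp},
\begin{equation}\label{theta}
\int_\A\Theta\,(\rho_0-\rho)\leq\int\Theta\,(\bar\rho-\rho)=\frac{R_++R_-}w\int|x|(\bar\rho-\rho)\leq2R_+ .
\end{equation}
Let $\chi_0(t)=\exp(-1/((t-\frac14)(4-t)))$ on $(\frac14,4)$ and zero elsewhere, and put $\chi=\chi_0/\sum_{j\in\mathbb Z}\chi_0(2^j\cdot)$. Then $|\chi^{(k)}|\leq C_{k,\eta}\chi^{1-\eta}$ for every $\eta>0$. The functions $T_\Lambda=\Theta\,\chi(\Theta/\Lambda)$ sum to $\Theta$ in $\A$, up to a bounded function supported in $\{\delta\leq C\}$.

Let $\bar k_d=k_d/\int k_d$. Convolution with $\bar k_d$ has a Taylor expansion in powers of $-d^2\nabla^2$, where $\nabla^2$ is the Laplacian. Inverting it to a high enough order $n=n(\ep)$, we find constants $\gamma_j$ such that
\[
S_\Lambda=T_\Lambda+\sum_{1\leq j<n}\gamma_j(d^2\nabla^2)^jT_\Lambda\quad\text{satisfies}\quad|S_\Lambda*\bar k_d-T_\Lambda|\leq C\Lambda^{1-2n\ep}\leq C\Lambda^{-10}.
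\]
We have $|S_\Lambda|\leq C\Lambda$. Taking $\eta$ small and using Young's inequality, we also have, with $\chi=\chi(\Theta/\Lambda)$,
\[
S_\Lambda\geq\tfrac14\Lambda\chi-C\Lambda^{1-2\ep}\chi^{1-\eta}\geq\tfrac18\Lambda\chi-C\Lambda^{-10}.
\]
All these functions are supported in a set of area at most $CR_+\Lambda$. Since $0\leq u_d\leq Cd^2$,
\[
\int T_\Lambda(\rho_0-\rho)\geq\frac2{\pi d^2}\int S_\Lambda\Big(u_d-\frac12\Big)-CR_+\geq\frac{c\Lambda}{d^2}\int_{\A_\Lambda}u_d-CR_+\Lambda^{2\ep}.
\]
Sum over $\Lambda$ and use \eqref{theta} and $u_d\geq0$. Finally $\Lambda|\A_\Lambda|/d^2\leq CR_+\Lambda^{2\ep}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, Item 2]
We estimate \eqref{goal}. Using a smooth dyadic partition of unity in the variable $\Theta$, write $V_0\mathbf 1_\A$ as a sum of functions $V_\Lambda$ supported in $\{\frac23\Lambda\leq\Theta\leq\frac32\Lambda\}$, plus a bounded function supported in $\{\delta\leq C\}$. The latter contributes $O(R_+)$. By \eqref{V0},
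\[
|V_\Lambda|\leq C\Lambda,\qquad |V_\Lambda(x)-V_\Lambda(y)|\leq C(1+|x-y|).
\]
For $\Lambda_0$ large, the $10d$-neighborhood of the support of $V_\Lambda$ lies in $\A_\Lambda$.

Let $\eta=\bar k_1*\eta^0$, where $\eta^0$ is a smooth radial probability density on the unit disc, and let $\eta_\lambda=\lambda^{-2}\eta(\cdot/\lambda)$. With $\lambda$ running over $d,d/2,\dots,2\lambda_0$ and $\lambda_0\in[1,2)$,
\[
V_\Lambda=V_\Lambda*\eta_d+\sum_\lambda V_\Lambda*(\eta_{\lambda/2}-\eta_\lambda)+(V_\Lambda-V_\Lambda*\eta_{\lambda_0}).
\]
The first term contributes
\[
\frac2{\pi d^2}\Big|\int(V_\Lambda*\eta^0_d)\Big(u_d-\frac12\Big)\Big|\leq CR_+w^{2\ep},
\]
by Lemma \ref{holes}.

By Newton's theorem, $\eta_{1/2}-\eta_1$ is the divergence of a smooth, odd, compactly supported vector field. The Dirac mass minus $\eta_1$ is the divergence of an integrable, odd, compactly supported one. Odd fields have integral zero, so only differences $V_\Lambda(x)-V_\Lambda(y)$ enter the convolutions. Each remaining term is therefore of the form $\mathrm{div}\,G$, with $|\nabla^kG|\leq C_k\lambda^{2-k}$ for the terms in the sum and $|G|\leq C$ for the last one. Its contribution is $-\int G\cdot\nabla\rho$.

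Cut $G$ by a partition of unity into pieces supported in balls of radius $d$ with bounded overlap. As $\lambda\leq d$, the bounds on $G$ are preserved. Proposition \ref{rigid} and Lemma \ref{holes} give
\[
\Big|\int G\cdot\nabla\rho\Big|\leq Cd^{1+\ep}\,d^{-2}\int_{\A_\Lambda}(1+u_d)\leq CR_+w^{3\ep}.
\]
There are $O(\log^2(2+w))$ terms in all. So \eqref{goal} is $O(R_+w^{4\ep})$, and $\ep$ was arbitrary.
\end{proof}

\subsection{The thermal regime and optimality}

\begin{proof}[Proof of Theorem \ref{main}, Item 3]
In the variable $s=|x|^2$, formula \eqref{mixture} says that $\rho/N$ is a mixture of the densities $\gamma_\ell(s)=s^\ell e^{-s}/\ell!$, in which $\ell-m\geq0$ has mean $N-1$. The profile $\varrho^{\thm}$ corresponds to $\gamma_m$. By the Cauchy--Schwarz inequality,
\[
\|\gamma_{\ell+1}-\gamma_\ell\|_{L^1}=\int\Big|\frac s{\ell+1}-1\Big|\gamma_\ell\,ds\leq(\ell+1)^{-1/2}.
\]
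Hence $\|\mu_N^{(1)}-\varrho^{\thm}\|_{L^1}\leq Nm^{-1/2}$.

By \eqref{EL}, $\varrho^{\MF}$ corresponds to a multiple of $e^g\gamma_m$ with $|g|\leq2N|\log(s/m)|$. For $m\geq N^2$ and $N$ large, the moments $\int(s/m)^{\pm4N}\gamma_m$ are bounded, and $\int\log^2(s/m)\gamma_m\leq C/m$. Therefore
\[
\|\varrho^{\MF}-\varrho^{\thm}\|_{L^1}\leq2\int|e^g-1|\gamma_m\leq2\int|g|e^{|g|}\gamma_m\leq CNm^{-1/2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, Item 4]
Let $m\leq N^2$. By \eqref{apriori}, $\rho$ is uniformly Lipschitz, whereas $\bar\rho$ jumps by $\rho_0$ at $|x|=R_+$. So on one side of this circle there is a collar of width $c$ where $\rho-\bar\rho$ has constant sign and modulus at least $\rho_0/4$. A $1$-Lipschitz bump supported in this collar gives $|\int V(\rho-\bar\rho)|\geq cR_+$. After scaling this is the claim.

For $m=0$ we have $\int(|x|^2-R_+^2)(\rho^{\MF}-\rho)=N$ and $|\rho^{\MF}-\rho|\leq Ce^{-c\delta}$. Cutting off $(|x|^2-R_+^2)/R_+$ at a large fixed distance from the edge produces a bounded Lipschitz $V$ with $\int V(\rho^{\MF}-\rho)\geq cR_+$.

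Finally let $m\geq N^2$. For $m\leq\ell\leq m+2N$, Stirling's formula gives
\[
\int_0^m(\gamma_\ell-\gamma_{\ell+1})\,ds=\gamma_{\ell+1}(m)\geq cm^{-1/2}.
\]
Testing against the indicator function of $\{s\leq m\}$ yields $\|\mu_N^{(1)}-\varrho^{\thm}\|_{L^1}\geq c(N-1)m^{-1/2}$.
\end{proof}

\end{document}
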